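\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sm}{\setminus}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ul}{\underline}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Corks for all exotic diffeomorphisms}
\author{Claude}
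\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every exotic diffeomorphism of a compact simply-connected 4-manifold is smoothly isotopic to one supported on a compact contractible submanifold. Krushkal, Mukherjee, Powell, and Warren proved this for diffeomorphisms that are trivialized by a single stabilization. We remove that hypothesis, and so answer their question about the Dehn twist on $K3\#K3$. The theorem also holds for pseudo-isotopies. In a closed 4-manifold, the support can be placed inside a topological 4-ball.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The purpose of this article is to show that exotic diffeomorphisms of simply-connected 4-manifolds can always be localized to contractible submanifolds.

Throughout, $X$ denotes a compact, oriented, simply-connected, smooth 4-manifold, possibly with boundary. Diffeomorphisms and isotopies of $X$ fix $\partial X$ pointwise. A diffeomorphism is \emph{exotic} if it is isotopic to $\Id$ through homeomorphisms but not through diffeomorphisms. It is \emph{$n$-stably trivial} if its extension by the identity to $X\#^n(S^2\times S^2)$ is smoothly isotopic to $\Id$. Every exotic diffeomorphism is $n$-stably trivial for some $n$. By a \emph{domain} we mean a compact, smooth, codimension zero submanifold of the interior of a 4-manifold. A diffeomorphism is \emph{supported on} a domain $C$ if it is the identity outside $C$.

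By the cork theorem of Curtis--Freedman--Hsiang--Stong~\cite{CFHS} and Matveyev~\cite{Mat}, two homeomorphic, closed, simply-connected smooth 4-manifolds differ only in a contractible domain. Krushkal, Mukherjee, Powell, and Warren found a counterpart for diffeomorphisms. They proved that a 1-stably trivial diffeomorphism can be isotoped to have support on a contractible domain, which together with the restricted diffeomorphism they call a \emph{diff-cork}~\cite[Theorem~1.1]{KMPW}. For an $n$-stably trivial diffeomorphism they obtained a support that is null-homotopic in $X$ and has the homotopy type of a wedge of at most $n(n-1)$ two-spheres~\cite[Theorem~1.4]{KMPW}. They left open whether diff-corks exist when $n\geq 2$. Our main result is that they do.

\begin{theorem}[Cork theorem for all exotic diffeomorphisms]\label{thm:main}
Let $X$ be a compact, simply-connected, smooth 4-manifold, and let $f\colon X\to X$ be a diffeomorphism that is topologically isotopic to $\Id$ rel.\ boundary. Then $f$ is smoothly isotopic rel.\ boundary to a diffeomorphism supported on a contractible domain $C\subseteq X$.
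\end{theorem}

The converse holds by work of Perron and Quinn~\cite{Per,Qui,GGHKP}, so the hypothesis on $f$ cannot be weakened.

We deduce Theorem~\ref{thm:main} from a statement about \emph{pseudo-isotopies}, the diffeomorphisms of $X\times I$ that fix $X\times\{0\}\cup\partial X\times I$ pointwise. We say that a pseudo-isotopy is supported on $C$ if it is the identity outside $C\times I$. A \emph{2-handlebody} is a compact 4-manifold built from handles of index at most two.

\begin{theorem}\label{thm:PI}
Let $F_1,\dots,F_m$ be smooth pseudo-isotopies of $X$. There is a contractible 2-handlebody $C\subseteq \Int X$ such that each $F_i$ is isotopic, through pseudo-isotopies, to one supported on $C$. If $X$ is closed, then $C$ can be chosen so that $X\sm C$ is simply-connected.
\end{theorem}

For pseudo-isotopies admitting a Cerf family with one eye, the first assertion is due to Krushkal--Mukherjee--Powell--Warren~\cite[\S4]{KMPW}. Shivkumar~\cite{Shi} showed that their diff-corks can be taken to have simply-connected complement.

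Here is the idea of the proof. A pseudo-isotopy is described by two collections of spheres $A=\bigsqcup A_i$ and $B=\bigsqcup B_j$ in a stabilization of $X$, and by two systems $V$ and $W$ of Whitney discs for them. It is supported on a domain derived from $A\cup B\cup V\cup W$. For $i\neq j$, every point of $A_i\cap B_j$ is paired by both $V$ and $W$. The discs therefore close up into cycles, and these cycles produce the 2-spheres in \cite[Theorem~1.4]{KMPW}. But handles can be cancelled as soon as their geometric intersection matrix is \emph{triangular}. We use only the discs of $V$ with $i\leq j$, and only the discs of $W$ with $i\geq j$. Then no off-diagonal point is paired twice, and once the diagonal has been dealt with, no cycles remain. Discarding the other discs changes the pseudo-isotopy by two factors, each of which involves just one system of discs and so is easy to localize.

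\begin{remark}
The new step is the use of two opposite triangular systems. We adopt the framework of \cite{KMPW}, where it is also observed that a family with excess intersections in only one off-diagonal entry is trivial~\cite[Lemma~6.2]{KMPW}. Factoring a pseudo-isotopy through an intermediate system of discs is a technique from \cite{Gab,GGHKP}. On the diagonal we use a weak form of Quinn's arc condition~\cite[\S4]{Qui}, which we obtain by a version of the switching operation of Gabai--Gay--Hartman~\cite[\S3]{GGH}. The handle arguments of Sections~\ref{sec:thin} and~\ref{sec:closed} are adapted from \cite{Sto,CFHS,Kir,MS}.
\end{remark}

\subsection*{Applications}
The Dehn twist $\delta$ along the neck of $K3\#K3$ is exotic by Kronheimer--Mrowka~\cite{KrM}, and Lin~\cite{Lin} proved that it is not 1-stably trivial. Question~1.5 of \cite{KMPW} asks whether it has a diff-cork.

\begin{corollary}\label{cor:K3}
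The Dehn twist $\delta$ is smoothly isotopic to a diffeomorphism of $K3\#K3$ supported on a contractible 2-handlebody.
\end{corollary}

The same conclusion holds for the further exotic Dehn twists found by Konno~\cite{Kon}.

Konno--Mallick~\cite{KoM} showed that, in general, no single compact contractible submanifold supports all exotic diffeomorphisms of $X$. They also localized a particular infinite rank group of exotic diffeomorphisms to the connected sum of $S^2\times S^2$ with an open contractible manifold. We show that an open contractible submanifold always suffices, for the whole group.

\begin{theorem}\label{thm:open}
There is a contractible open subset $\mathcal{U}\subseteq\Int X$ such that every exotic diffeomorphism of $X$ is smoothly isotopic to one with compact support in $\mathcal{U}$.
\end{theorem}

Our last application uses the simply-connected complement in Theorem~\ref{thm:PI}. The passage from a contractible domain to an open set homeomorphic to $\R^4$ was used for particular diffeomorphisms in \cite{KLMM,Shi}.

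\begin{theorem}\label{thm:ball}
Suppose that $X$ is closed. Given finitely many exotic diffeomorphisms of $X$, there is a locally flat topological 4-ball $D\subseteq X$ such that each of them is smoothly isotopic to a diffeomorphism with compact support in $\Int D$.
\end{theorem}

So every exotic diffeomorphism of a closed $X$ is smoothly isotopic to one that is topologically trivial by the Alexander trick. In general $D$ cannot be a smooth ball, by the proof of \cite[Theorem~1.7]{KMPW}. Our methods do not settle the following.

\begin{question}
For $X$ closed, can the set $\mathcal{U}$ in Theorem~\ref{thm:open} be chosen homeomorphic to~$\R^4$?
\end{question}

\subsubsection*{Organization}
Section~\ref{sec:Cerf} recalls the normal form for a pseudo-isotopy and splits it into two halves. Section~\ref{sec:thin} shows that it suffices to factor a pseudo-isotopy into pieces whose supports are homotopy equivalent to graphs. Section~\ref{sec:triangular} studies triangular Whitney systems. In Section~\ref{sec:proof} we construct the factorization and prove Theorems~\ref{thm:main} and~\ref{thm:open}. Section~\ref{sec:closed} treats closed manifolds, completing the proofs of Theorems~\ref{thm:PI} and~\ref{thm:ball}.

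\section{Pseudo-isotopies and Cerf families}\label{sec:Cerf}

The pseudo-isotopies of $X$ form a group $\cP(X)$ under composition. We write $F\sim F'$ if $F$ and $F'$ are joined by a path in $\cP(X)$. If $F$ is supported on $S$ and $g_t$ is an ambient isotopy of $X$, then conjugating by $g_t\times\Id$ shows that $F$ is isotopic to a pseudo-isotopy supported on $g_1(S)$. Thus supports may be moved freely by ambient isotopy.

The link with diffeomorphisms is the following result. See \cite[Theorem~2.5]{KMPW} for a derivation in this generality.

\begin{theorem}[{\cite{Kre,Qui,Sae,OP}}]\label{thm:Kreck}
If a diffeomorphism $f$ of $X$ is topologically isotopic to $\Id$ rel.\ boundary, then $f=F|_{X\times\{1\}}$ for some $F\in\cP(X)$.
\end{theorem}

\subsection{Straightenings}
A \emph{gradient pair} $(q,v)$ consists of a function $q\colon X\times I\to I$ and a gradient-like vector field $v$ for $q$. We require that $q^{-1}(i)=X\times\{i\}$ for $i=0,1$, that all critical points are interior and either nondegenerate or of birth-death type, and that $(q,v)$ agrees with $(\mathrm{pr}_I,\partial/\partial s)$ along $\partial X\times I$.

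Let $\Lambda\subseteq\Int X$ be the compact set of points $x$ such that the trajectory of $v$ starting at $(x,0)$ does not reach $X\times\{1\}$. For $x\notin\Lambda$, let $\iota(x,s)$ be the point of this trajectory at which $q=s$. This defines an embedding
\[\iota\colon (X\sm\Lambda)\times I\to X\times I.\]

\begin{definition}
Let $S\subseteq X$ be a domain with $\Lambda\subseteq\Int S$. An \emph{$S$-straightening} of $(q,v)$ is a pseudo-isotopy that agrees with $\iota$ on $(X\sm\Int S)\times I$.
\end{definition}

An $S$-straightening is an $S'$-straightening for every domain $S'\supseteq S$. It is also immediate from the definition that
\begin{equation}\label{eq:difference}
\text{if $P$ and $P'$ are $S$-straightenings of $(q,v)$, then $P^{-1}P'$ is supported on $S$.}
\end{equation}
The next lemma is a variant of \cite[Lemma~2.4]{KMPW} in which the domain is allowed to move.

\begin{lemma}\label{lem:transport}
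Let $(q_t,v_t)$, $t\in[a,b]$, be a smooth family of gradient pairs, and let $S_t$ be an isotopy of domains with $\Lambda_t\subseteq\Int S_t$ for all $t$. Then every $S_a$-straightening $P$ of $(q_a,v_a)$ is isotopic to an $S_b$-straightening of $(q_b,v_b)$.
\end{lemma}

\begin{proof}
Choose an ambient isotopy $g_t$ of $X$ with $g_a=\Id$ and $g_t(S_a)=S_t$. Put $E:=X\sm\Int S_a$, and consider the smooth family of embeddings
\[e_t:=\iota_t\circ(g_t\times\Id)\colon E\times I\to X\times I.\]
Its velocity field is tangent to $X\times\{0,1\}$, vanishes on $\partial X\times I$, and agrees over $X\times\{0\}$ with the velocity field of $g_t$. Extend it to a time-dependent vector field on $X\times I$ with the same three properties, and integrate. We obtain an isotopy $G_t$ of $X\times I$ with $G_a=\Id$ and $G_t\circ e_a=e_t$, which equals $g_t$ on $X\times\{0\}$ and fixes $\partial X\times I$.

Then $P_t:=G_t\circ P\circ(g_t^{-1}\times\Id)$ is a path in $\cP(X)$ starting at $P$. Since $P=e_a$ on $E\times I$, we have $P_t=\iota_t$ on $g_t(E)\times I$.
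\end{proof}

\subsection{Nested eye families}
A \emph{sphere pair} $(A,B)$ in an oriented 4-manifold consists of two transverse embedded submanifolds $A=A_1\sqcup\dots\sqcup A_n$ and $B=B_1\sqcup\dots\sqcup B_n$, whose components are oriented 2-spheres with trivial normal bundles, such that $A_i\cdot B_j=\delta_{ij}$ algebraically. A \emph{Whitney system} is a set of pairwise disjoint, embedded, framed Whitney discs for points of $A\cap B$, with interiors disjoint from $A\cup B$. It is \emph{complete} if $|A_i\cap B_j|=\delta_{ij}$ after the corresponding Whitney moves. By convention, Whitney moves and finger moves move $A$ and fix $B$.

A \emph{Cerf family} for $F\in\cP(X)$ is a smooth family of gradient pairs $(q_t,v_t)$, $t\in[0,1]$, from $(\mathrm{pr}_I,\partial/\partial s)$ to its push-forward under $F$. Thus $\Lambda_0=\Lambda_1=\emptyset$, $\iota_0=\Id$, and $\iota_1=F$. We use the standard normal form for such families. Part~(i) is due to Hatcher--Wagoner~\cite{HW}, part~(ii) is Quinn's ordering of finger and Whitney moves~\cite[\S4.1]{Qui}, and part~(iii) uses Cerf's uniqueness of births and deaths~\cite[Chapter~III]{Cerf}. Accounts can be found in \cite[\S2]{GGHKP} and \cite[\S\S2.2 and 3.1]{KMPW}.

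\begin{theorem}\label{thm:normal}
Every $F\in\cP(X)$ has a Cerf family with the following properties, for some $n\geq0$.
\begin{enumerate}[(i)]
\item For $t\in[1/4,3/4]$, the function $q_t$ is Morse. Its critical points are $n$ points of index~2 below the level $M_t:=q_t^{-1}(1/2)$ and $n$ points of index~3 above it. No trajectory joins two critical points of the same index.
\item Let $A^t,B^t\subseteq M_t$ be the ascending spheres of the index~2 points and the descending spheres of the index~3 points. Then $(A,B):=(A^{1/2},B^{1/2})$ is a sphere pair in the \emph{middle-middle level} $M:=M_{1/2}$, and it has two complete Whitney systems $V$ and $W$. Under a smooth family of identifications $M_t\cong M$, we have $B^t=B$, while $A^t$ performs the Whitney moves along $V$ as $t$ decreases from $1/2$ to $1/4$, and those along $W$ as $t$ increases from $1/2$ to $3/4$.
\item The critical points are created by $n$ standard births before time $1/4$ and removed by $n$ standard deaths after time $3/4$. These can be given arbitrarily small support, so that $\Lambda_t$ lies in a prescribed neighborhood of $\Lambda_{1/4}$ for $t\leq1/4$, and of $\Lambda_{3/4}$ for $t\geq 3/4$.
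\end{enumerate}
\end{theorem}

\subsection{Domains in the middle-middle level}\label{subsec:domains}
Fix such a family and write $(q,v):=(q_{1/2},v_{1/2})$. From now on, straightenings are straightenings of $(q,v)$ unless we say otherwise.

Let $R\subseteq M$ be a domain containing $A\cup B$ in its interior. The trajectories through $M\sm R$ run from $X\times\{0\}$ to $X\times\{1\}$. Let $Z_R\subseteq X\times I$ be the complement of their union, and set
\[\ul R:=Z_R\cap(X\times\{0\})\subseteq X.\]
We will use the following standard facts.
\begin{itemize}
\item $Z_R$ is a cobordism with product sides, built on $\ul R\times I$ from $n$ 2-handles and $n$ 3-handles. Its middle level is $R$, the belt spheres of the 2-handles are the $A_i$, and the attaching spheres of the 3-handles are the $B_j$.
\item Hence $\ul R$ is the result of surgering $R$ along $A$, and $Z_R$ is homotopy equivalent to $R$ with a 3-cell attached along each $A_i$ and each $B_j$.
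\item The flow identifies $M\sm R$ with $X\sm\ul R$. The assignment $R\mapsto\ul R$ is an inclusion-preserving bijection onto the set of domains in $X$ that contain $\Lambda$ in their interior.
\end{itemize}

Let $R_V$ and $R_W$ be regular neighborhoods of $A\cup B\cup V$ and $A\cup B\cup W$ in $M$, in whose interiors the respective Whitney moves take place. The following is a two-sided version of the Quinn Core Lemma~\cite[Lemma~3.3]{KMPW}.

\begin{lemma}\label{lem:halves}
There are an $\ul{R_V}$-straightening $P_V$ and an $\ul{R_W}$-straightening $P_W$ with $P_V\sim\Id$ and $P_W\sim F$.
\end{lemma}

\begin{proof}
For $t\in[1/2,3/4]$, regard $R_W$ as a domain in $M_t$. It contains $A^t\cup B^t$ in its interior by Theorem~\ref{thm:normal}(ii). Applying the construction above to $(q_t,v_t)$ gives an isotopy of domains $S_t\subseteq X$ with $\Lambda_t\subseteq\Int S_t$ and $S_{1/2}=\ul{R_W}$. For $t\geq3/4$ put $S_t:=S_{3/4}$. By (iii) we may assume that $\Lambda_t\subseteq\Int S_t$ for these $t$ as well.

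Now $F=\iota_1$ is an $S_1$-straightening of $(q_1,v_1)$. Apply Lemma~\ref{lem:transport} with time reversed, first on $[3/4,1]$ and then on $[1/2,3/4]$, to obtain $P_W$. The same argument on $[0,1/2]$, starting from $\Id=\iota_0$, gives $P_V$.
\end{proof}

\section{Thin domains}\label{sec:thin}

In this section we isolate a class of supports that can be merged with one another and enlarged to contractible domains. Both lemmas follow \cite[Lemma~3.10 and Theorem~4.2]{KMPW}; we include the short proofs.

\begin{definition}
A domain is \emph{thin} if it is a 2-handlebody and is homotopy equivalent to a finite graph, not necessarily connected.
\end{definition}

\begin{lemma}\label{lem:encase}
Every thin domain $S\subseteq X$ is contained in a contractible 2-handlebody $C\subseteq\Int X$.
\end{lemma}

\begin{proof}
Adding 1-handles preserves thinness. So we may assume first that $S$ is nonempty and connected, and then that $X$ is obtained from $S$ by attaching handles of index at least two. Let $x_1,\dots,x_k$ be a basis of the free group $\pi_1(S)$. Since $X$ is simply-connected, the attaching circles of the 2-handles normally generate $\pi_1(S)$. Since $S$ is a 2-handlebody, $\pi_1(\partial S)\to\pi_1(S)$ is onto. Hence a handle slide can multiply the class of one attaching circle by any conjugate of the class of another, or of its inverse.

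Introduce $k$ cancelling 2/3-handle pairs, and slide the new 2-handles over the old ones until the $i$th new attaching circle represents $x_i$. Let $C$ be the union of $S$ and the new 2-handles. This is a simply-connected 2-handlebody with Euler characteristic one, so it is contractible.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $S,S'\subseteq X$ be thin. There is a thin domain $T$ whose interior contains $S$ and an ambiently isotopic copy of $S'$.
\end{lemma}

\begin{proof}
Let $K$ and $K'$ be 2-dimensional spines of $S$ and $S'$. After an isotopy of $S'$, they meet transversely in finitely many interior points of their 2-cells. Identifying two points has the same effect on homotopy type as joining them by an arc. So $K\cup K'$ is homotopy equivalent to a graph, and a regular neighborhood $T_0$ of it is thin. There are ambient isotopies shrinking each of $S$ and $S'$ into $\Int T_0$. Let $T$ be the preimage of $T_0$ under the end of the first of these.
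\end{proof}

\begin{corollary}\label{cor:subgroup}
The classes in $\pi_0\cP(X)$ that have a representative supported on a thin domain form a subgroup. Any finitely many of them have representatives supported on a common contractible 2-handlebody.
\end{corollary}

\begin{proof}
Supports may be moved by ambient isotopy, so by Lemma~\ref{lem:merge} finitely many such classes have representatives supported on one thin domain. So do their products and inverses. Now apply Lemma~\ref{lem:encase}.
\end{proof}

\section{Triangular Whitney systems}\label{sec:triangular}

We continue with the notation of Section~\ref{subsec:domains}.

\subsection{Cancelling handles with half of the discs}

\begin{definition}
A Whitney system for $(A,B)$ is \emph{triangular} if, after its Whitney moves, each $A_i\cap B_i$ is a single point, and either $A_i\cap B_j=\emptyset$ for all $i<j$ or $A_i\cap B_j=\emptyset$ for all $i>j$.
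\end{definition}

Given a complete system $U$, let $U_{\leq}$ be the set of its discs that pair points of $A_i\cap B_j$ with $i\leq j$, and define $U_{\geq}$ similarly. Each of $U$, $U_\leq$, and $U_\geq$ is triangular.

\begin{lemma}\label{lem:triangular}
Let $\cD$ be a triangular Whitney system, and let $R\subseteq M$ be a domain containing $A\cup B\cup\cD$ in its interior. Then $Z_R$ is a product cobordism relative to its sides. In particular, an $\ul R$-straightening exists.
\end{lemma}

\begin{proof}
The Whitney moves along $\cD$ are an isotopy in the interior of the middle level $R$ of $Z_R$. After performing them, and reversing the order of the indices if necessary, we have a handle decomposition of $Z_R$ in which $|A_i\cap B_i|=1$ and $A_i\cap B_j=\emptyset$ for $i<j$.

The attaching spheres $B_2,\dots,B_n$ miss the belt sphere $A_1$. We may therefore attach the first 2-handle and the first 3-handle after all the other handles. These two handles cancel, because $A_1$ meets $B_1$ transversely in one point~\cite[Theorem~5.4]{Mil}. The intersections among the remaining spheres are unchanged, so by induction all the handles cancel.

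All of this takes place away from the sides of $Z_R$. We obtain a diffeomorphism $\ul R\times I\to Z_R$ that is the identity on $\ul R\times\{0\}$ and agrees with $\iota$ near $\partial\ul R\times I$. Its extension by $\iota$ is an $\ul R$-straightening.
\end{proof}

\subsection{The homotopy type of a partial core}
Let $\cD'$ and $\cD''$ be Whitney systems. By a small isotopy of $\cD'$ through Whitney systems we can put them in \emph{general position}. This means that their boundary arcs meet transversely in $A$ and in $B$, with distinct tangent directions at shared corners, and that their interiors meet transversely in finitely many points. The \emph{pairing graph} of $\cD'\cup\cD''$ has vertex set $A\cap B$ and one edge for each disc, joining the two points that the disc pairs. Two discs that pair the same points give a cycle of length two.

\begin{lemma}\label{lem:forest}
Let $\cD'$ be a triangular Whitney system, and let $\cD''$ be a Whitney system, possibly empty, in general position with $\cD'$. Suppose that the pairing graph of $\cD'\cup\cD''$ is a forest. If $R$ is a regular neighborhood of $K:=A\cup B\cup\cD'\cup\cD''$, then $\ul R$ is thin.
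\end{lemma}

\begin{proof}
Since $K$ is a 2-complex containing $A$, the manifold $R$ is obtained from $A\times D^2$ by attaching handles of index at most two. Surgery along $A$ replaces $A\times D^2$ by $n$ copies of $S^1\times D^3$. So $\ul R$ is a 2-handlebody.

By Lemma~\ref{lem:triangular} we have $\ul R\simeq Z_R$. In turn $Z_R$ is homotopy equivalent to the complex $\widehat K$ obtained from $K$ by attaching a 3-cell along each $A_i$ and each $B_j$. We build $\widehat K$ in three steps.

The union of $A\cup B$ with the 3-cells consists of $2n$ balls glued together at points. It is homotopy equivalent to the graph $\Delta$ that has a vertex for each sphere and an edge $e_p$ from $A_i$ to $B_j$ for each $p\in A_i\cap B_j$.

Next attach the Whitney discs abstractly, with disjoint interiors. A disc pairing $p$ and $p'$ is attached along a loop homotopic to $e_pe_{p'}^{-1}$. Crossings between boundary arcs have no effect on this homotopy class. So the result is homotopy equivalent to $\Delta$ with a bigon attached along $e_pe_{p'}^{-1}$ for each edge $pp'$ of the pairing graph. A forest with at least one edge has a vertex $p$ of valence one. Then $e_p$ is a free face of a bigon, and collapsing that bigon removes a leaf from the forest. Repeating this, we collapse all the bigons and are left with a graph.

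Finally, $\widehat K$ is obtained by identifying finitely many pairs of points, one pair for each intersection between the interiors of $\cD'$ and $\cD''$. Up to homotopy this adds edges to the graph.
\end{proof}

The pairing graph of a single Whitney system is a disjoint union of edges and vertices. Hence $\ul{R_V}$ and $\ul{R_W}$ are thin.

\subsection{Switching along the diagonal}
The diagonal discs appear in both triangular halves, so we must prevent them from forming cycles. We need only control which points are paired, but we need to do so inside a given simply-connected domain.

\begin{lemma}\label{lem:switch}
Let $(A,B)$ be a sphere pair in the interior of a simply-connected 4-manifold $N$, with a complete Whitney system $V$ in $\Int N$. Let $p\in A_i\cap B_i$ be a negative point, and let $r\in A_i\cap B_i$ be the positive point that $V$ leaves unpaired. Then there is a complete Whitney system in $\Int N$ that pairs $p$ with $r$, and pairs every other negative point of $A\cap B$ as $V$ does.
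\end{lemma}

\begin{proof}
The Whitney moves along $V$ turn $A$ into a collection $A^0$ with $|A^0_j\cap B_k|=\delta_{jk}$ and $A_i^0\cap B_i=\{r\}$. Conversely, $A$ is obtained from $A^0$ by finger moves along disjoint arcs $\gamma_D$, $D\in V$, and the discs of $V$ are the finger discs. A regular neighborhood of $A^0\cup B$ is a disjoint union of punctured copies of $S^2\times S^2$. Its boundary consists of 3-spheres, so $N\sm(A^0\cup B)$ is simply-connected by van Kampen's theorem.

Let $D\in V$ be the disc with a corner at $p$, and let $A^1$ be the result of doing only the finger move along $\gamma_D$. Recall that, up to ambient isotopy preserving $A^0$ and $B$, a finger move depends only on the homotopy class of its arc in the complement of $A^0\cup B$; see \cite{Cas} and \cite[\S1.5]{FQ}. (Homotopic arcs in a 4-manifold are isotopic, and the framing of the arc is immaterial because $\pi_1SO(2)\to\pi_1SO(3)$ is onto.) The complement is simply-connected, so to understand $(A^1,B)$ we may use any finger move from $A_i^0$ to $B_i$. We use the following one.

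Choose coordinates $(x,y,u,w)$ centered at $r$, in which $B=\{u=w=0\}$ and $A^0=\{u=x,\ w=y\}$. Deform $A^0$ to
\[\{u=h(x,y),\ w=y\}\]
by a compactly supported deformation of the function $x$, away from the origin, that creates one pair of zeros on the $x$-axis. We arrange that $h$ is independent of $y$ for $y$ near $0$, and that $h(\,\cdot\,,0)$ has exactly three zeros $0=x_0<x_1<x_2$, all simple. This is a finger move. The signs of the three intersection points alternate, so $x_0$ corresponds to $r$ and $x_1$ to $p$.

Near the plane $\{y=w=0\}$, the two surfaces are the products of the curves $\{u=h(x,0)\}$ and $\{u=0\}$ with two transverse lines in the $(y,w)$-plane. This is the standard model for a Whitney move. So the planar region between the two curves over $[x_0,x_1]$ is a framed embedded Whitney disc $D'$ for $(A^1,B)$, which pairs $p$ with $r$.

Return to the original position of $A^1$. By general position we may assume that $D'$ misses the remaining finger arcs, including their endpoints. Up to an ambient isotopy preserving $B$, the remaining finger moves can be done so close to their arcs that they miss $D'$. Their finger discs, together with $D'$, form the required system.
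\end{proof}

\begin{corollary}\label{cor:arc}
Let $N\subseteq M$ be a simply-connected domain containing $A\cup B\cup V$ in its interior. Then there is a complete Whitney system $U$ in $\Int N$ such that the pairing graph of $U\cup W$ restricts to a path on each set $A_i\cap B_i$.
\end{corollary}

\begin{proof}
Fix $i$. Label the negative points of $A_i\cap B_i$ by $p_1,\dots,p_k$ and the positive points by $r_0,\dots,r_k$, so that $W$ pairs $p_j$ with $r_j$. A complete system determines a bijection
\[\{*,p_1,\dots,p_k\}\to\{r_0,\dots,r_k\},\]
where $*$ is sent to the unpaired point. Lemma~\ref{lem:switch} allows us to precompose this bijection with any transposition $(*\ p_j)$, without changing the pairing on the other sets $A_{i'}\cap B_{j'}$. These transpositions generate the symmetric group. So, starting from $V$, we can reach a system that pairs $p_j$ with $r_{j-1}$ for all $j$. The pairing graph on $A_i\cap B_i$ is then the path $r_0,p_1,r_1,\dots,p_k,r_k$. Repeat this for each $i$.
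\end{proof}

\section{A cork theorem for arbitrary pseudo-isotopies}\label{sec:proof}

We now come to the main step.

\begin{proposition}\label{prop:three}
Every $F\in\cP(X)$ is isotopic to a product of three pseudo-isotopies, each of which is supported on a thin domain.
\end{proposition}

\begin{proof}
Choose a Cerf family as in Theorem~\ref{thm:normal}, and let $P_V$ and $P_W$ be as in Lemma~\ref{lem:halves}. Then $F\sim P_V^{-1}P_W$. If $n=0$ there is nothing to prove, so assume $n\geq1$.

By Lemmas~\ref{lem:forest} and~\ref{lem:encase}, the domain $\ul{R_V}$ lies in a contractible 2-handlebody. Write this 2-handlebody as $\ul N$, for a domain $N\subseteq M$ containing $R_V$. By Lemma~\ref{lem:triangular} we have $Z_N\cong\ul N\times I$. Since $Z_N$ is obtained from $N$, up to homotopy, by attaching 3-cells, $N$ is simply-connected. Let $U$ be the complete Whitney system in $\Int N$ provided by Corollary~\ref{cor:arc}. We may assume that it is in general position with $W$.

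Let $Q$ be a regular neighborhood in $M$ of
\[A\cup B\cup U_{\leq}\cup W_{\geq}.\]
Consider the pairing graph of $U_\leq\cup W_\geq$. It is the disjoint union of its restrictions to the sets $A_i\cap B_j$.
\begin{itemize}
\item If $i<j$, only discs of $U$ occur, so the restriction is a disjoint union of edges.
\item If $i>j$, only discs of $W$ occur, so again it is a disjoint union of edges.
\item If $i=j$, the restriction is a path, by the choice of $U$.
\end{itemize}
So the pairing graph is a forest, and $\ul Q$ is thin by Lemma~\ref{lem:forest}.

Choose regular neighborhoods
\[R'\subseteq N\cap Q\ \text{ of }\ A\cup B\cup U_\leq\qquad\text{and}\qquad R''\subseteq Q\cap R_W\ \text{ of }\ A\cup B\cup W_\geq.\]
The systems $U_\leq$ and $W_\geq$ are triangular. So by Lemma~\ref{lem:triangular} there exist an $\ul{R'}$-straightening $P'$ and an $\ul{R''}$-straightening $P''$. Write
\begin{equation}\label{eq:factor}
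F\sim P_V^{-1}P_W=\big(P_V^{-1}P'\big)\,\big((P')^{-1}P''\big)\,\big((P'')^{-1}P_W\big).
\end{equation}
Both $P_V$ and $P'$ are $\ul N$-straightenings. Both $P'$ and $P''$ are $\ul Q$-straightenings. Both $P''$ and $P_W$ are $\ul{R_W}$-straightenings. By \eqref{eq:difference}, the three factors are supported on $\ul N$, $\ul Q$, and $\ul{R_W}$ respectively, and these domains are thin.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:PI}]
By Proposition~\ref{prop:three}, the subgroup in Corollary~\ref{cor:subgroup} is all of $\pi_0\cP(X)$. The second statement of that corollary gives $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:K3}]
By Theorem~\ref{thm:Kreck}, $f=F|_{X\times\{1\}}$ for some pseudo-isotopy $F$. Isotope $F$ to have support on a contractible 2-handlebody $C$. The restriction of this isotopy to $X\times\{1\}$ is a smooth isotopy rel.\ boundary from $f$ to a diffeomorphism supported on $C$. The corollary is the case $f=\delta$.
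\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
The group of boundary-fixing diffeomorphisms of $X$ is second countable and locally path-connected, so it has countably many components. Let $f_1,f_2,\dots$ represent those components that are topologically trivial. Each $f_k$ can be isotoped to have support on a thin domain $S_k$.

Let $C_0$ be a 4-ball in $\Int X$. Given a contractible 2-handlebody $C_{k-1}$, Lemmas~\ref{lem:merge} and~\ref{lem:encase} provide a contractible 2-handlebody $C_k$ whose interior contains $C_{k-1}$ and an isotopic copy of $S_k$. Then $f_k$ is isotopic to a diffeomorphism supported on $C_k$. The open manifold $\mathcal{U}:=\bigcup_k\Int C_k$ has trivial homotopy groups, so it is contractible.
\end{proof}

\section{Simply-connected complements and topological balls}\label{sec:closed}

In this section $X$ is closed. A subset of a simply-connected 4-manifold is \emph{$\pi_1$-negligible} if its complement is simply-connected. We will rerun the proof above with $\pi_1$-negligible thin domains. Note that for any thin $S\subseteq X$, duality gives
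\begin{equation}\label{eq:H1}
H_1(X\sm S)\cong H^3(X,S)=0,
\end{equation}
since $H^2(S)=0=H^3(X)$.

\subsection{Finger moves}
The first lemma is an application of Casson's method~\cite{Cas}; compare the finger lemma of Melvin--Schwartz~\cite[\S2]{MS}.

\begin{lemma}\label{lem:Casson}
Let $K_1$ and $K_2$ be $\pi_1$-negligible 2-complexes in a closed simply-connected 4-manifold $Y$. Suppose that they have a common subcomplex $K_0$, possibly empty, and are otherwise in general position, and that $H_1(Y\sm(K_1\cup K_2))=0$. Then there is an ambient isotopy of $K_1$, fixed near $K_0$, after which $K_1$ and $K_2$ are again in general position and $K_1\cup K_2$ is $\pi_1$-negligible.
\end{lemma}

\begin{proof}
Let $G:=\pi_1(Y\sm(K_1\cup K_2))$. Every loop in this complement bounds a disc in $Y\sm K_2$, which we can make transverse to $K_1$. So $G$ is generated by meridians of the 2-cells of $K_1\sm K_0$, with arbitrary basing paths. Since $G$ is finitely generated, finitely many such meridians $a_1,\dots,a_k$ suffice. In the same way $G$ is generated by finitely many meridians $b_1,\dots,b_\ell$ of 2-cells of $K_2\sm K_0$.

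A finger move of $K_1$ through $K_2$, along the arc formed from the basing paths of $a_i$ and $b_j$, changes $G$ by adding the relation $[a_i,b_j]=1$~\cite{Cas}. After doing this for all $i$ and $j$, the fundamental group of the complement is an abelian quotient of $G$. It is trivial because $G$ is perfect.
\end{proof}

\subsection{A handle decomposition}
The next lemma uses Stong's technique~\cite{Sto} for controlling a handle decomposition and its dual at the same time; see also \cite{CFHS,Kir} and the encasement lemma in \cite[\S2]{MS}.

\begin{lemma}\label{lem:encase2}
Every $\pi_1$-negligible thin domain $S\subseteq X$ is contained in a $\pi_1$-negligible contractible 2-handlebody.
\end{lemma}

\begin{proof}
Adding 1-handles to $S$ does not change the fundamental group of its complement. So we may assume that $S$ is connected and that
\[X=S\cup h_1\cup\dots\cup h_m\cup Y,\]
where the $h_j$ are 2-handles and $Y$ consists of 3-handles and one 4-handle. The groups $G:=\pi_1(S)$ and $G^*:=\pi_1(Y)$ are free. For a 2-handle $h$, let $r(h)\in G$ and $s(h)\in G^*$ be the classes of its attaching circle and its belt circle, each defined up to conjugacy. The $r(h)$ normally generate $G$ because $X$ is simply-connected. The $s(h)$ normally generate $G^*$ because $X\sm S$ is simply-connected.

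Let $\Omega:=\partial S\cap\partial Y$, the complement in $\partial S$ of the attaching regions. The group $\pi_1(\Omega)$ maps onto each of $G$ and $G^*$. The framed longitude of the attaching circle of $h$ maps to $(r(h),1)\in G\times G^*$, and its meridian maps to $(1,s(h))$. It follows that $\pi_1(\Omega)\to G\times G^*$ is onto.

Sliding $h$ over $h'$ along an arc in $\Omega$ also slides the dual of $h'$ over the dual of $h$, along the same arc and with the opposite sign. So for any $a\in G$, $b\in G^*$, and $\varepsilon=\pm1$, there is a slide of $h$ over $h'$ whose only effect on the classes is
\begin{equation}\label{eq:slide}
r(h)\mapsto r(h)\cdot a\,r(h')^{\varepsilon}a^{-1},\qquad s(h')\mapsto s(h')\cdot b\,s(h)^{-\varepsilon}b^{-1}.
\end{equation}
Handle slides and the creation of cancelling pairs preserve both normal generation properties, so \eqref{eq:slide} is available at every stage below.

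\emph{Step 1.} Let $x_1,\dots,x_k$ be a basis of $G$. Create $k$ cancelling 2/3-pairs, with 2-handles $E_1,\dots,E_k$, and add the new 3-handles to $Y$. Slide the $E_i$ over the $h_j$ until $r(E_i)=x_i$. Then $S\cup\bigcup_i E_i$ is contractible, so its complement has trivial first homology. That complement is $Y$ together with the duals of the $h_j$. Therefore $s(h_1),\dots,s(h_m)$ generate the abelianization of the enlarged group $G^*$.

\emph{Step 2.} Let $u_1,\dots,u_\ell$ be a basis of $G^*$. Create $\ell$ cancelling 1/2-pairs, with 2-handles $T_1,\dots,T_\ell$, and add the new 1-handles to $S$. This adds free generators $z_1,\dots,z_\ell$ to $G$, with $r(T_p)=z_p$ and $s(T_p)=1$. The classes $s(h_j)$ and $s(E_i)$ normally generate $G^*$. So by sliding the $h_j$ and $E_i$ over the $T_p$ we can arrange that $s(T_p)=u_p$ for all $p$. These slides do not change $r(T_p)$ or $s(h_j)$, and they change $r(E_i)$ only by conjugates of the $z_p^{\pm1}$.

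\emph{Step 3.} Slide $T_p$ over $h_j$ twice, using the same $a$, opposite signs, and arbitrary $b,b'\in G^*$. No class $r(h)$ changes, and $s(h_j)$ is multiplied by $bu_p^{-1}b^{-1}\cdot b'u_pb'^{-1}$. The set of such elements is closed under inversion and generates $[G^*,G^*]$. So we can replace each $s(h_j)$ by any element with the same image in the abelianization $\Z^\ell$.

By Step~1 these images form a generating $m$-tuple of $\Z^\ell$. Such a tuple is obtained from $(e_1,\dots,e_\ell,0,\dots,0)$ by elementary transformations. Applying the corresponding Nielsen transformations to $(u_1,\dots,u_\ell,1,\dots,1)$ lifts it to a generating tuple of $G^*$. We may thus arrange that the $s(h_j)$ generate $G^*$.

Let $C$ be the union of the enlarged $S$ with the $E_i$ and the $T_p$. The $T_p$ kill the $z_p$, and the $E_i$ then kill the $x_i$. So $C$ is a simply-connected 2-handlebody with Euler characteristic one, and hence is contractible. Its complement has fundamental group $G^*/\langle\!\langle s(h_1),\dots,s(h_m)\rangle\!\rangle$, which is trivial.
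\end{proof}

\subsection{Proofs of Theorems~\ref{thm:PI} and~\ref{thm:ball}}

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:PI}]
Suppose that $S$ and $S'$ in Lemma~\ref{lem:merge} are $\pi_1$-negligible. By \eqref{eq:H1} we can apply Lemma~\ref{lem:Casson} to their spines, with $K_0=\emptyset$, before taking the regular neighborhood. Then $T$ is $\pi_1$-negligible too. In view of Lemma~\ref{lem:encase2}, it therefore suffices to show that the three factors in \eqref{eq:factor} can be taken, up to isotopy, to have $\pi_1$-negligible thin supports.

The manifold $M$ is simply-connected, since $X\times I$ is obtained from it up to homotopy by attaching 3-cells. We claim that $A\cup B\cup\cD$ is $\pi_1$-negligible in $M$ whenever $\cD$ is a subset of a complete Whitney system.

First let $\cD$ be complete, and let $A^0$ be the result of its Whitney moves. A regular neighborhood of $A\cup B\cup\cD$ is isotopic to a regular neighborhood of the union of $A^0\cup B$ with the finger arcs; see \cite[proof of Lemma~3.3]{KMPW}. The complement of $A^0\cup B$ is simply-connected, as in the proof of Lemma~\ref{lem:switch}, and removing arcs does not change this. Next, omitting discs from $\cD$ replaces the fundamental group of the complement by a quotient, because loops can be pushed off discs. This proves the claim.

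Since $X\sm\ul R\cong M\sm R$, the domains $\ul{R_V}$ and $\ul{R_W}$ are $\pi_1$-negligible. By Lemma~\ref{lem:encase2} we can choose $\ul N$ to be $\pi_1$-negligible as well. This deals with the first and third factors.

For the middle factor, put
\[K_0:=A\cup B,\qquad K_1:=K_0\cup U_\leq,\qquad K_2:=K_0\cup W_\geq.\]
By the claim, $K_1$ and $K_2$ are $\pi_1$-negligible. By \eqref{eq:H1} applied to $\ul Q$, the complement of $K_1\cup K_2$ has trivial first homology. Lemma~\ref{lem:Casson} gives an ambient isotopy $\varphi_t$ of $M$, fixed near $A\cup B$, such that $\varphi_1(K_1)\cup K_2$ is $\pi_1$-negligible. Let $\widetilde Q$ be a regular neighborhood of this complex. The pairing graph has not changed, so $\ul{\widetilde Q}$ is thin by Lemma~\ref{lem:forest}, and it is $\pi_1$-negligible.

Choose $R'$ and $R''$ so small that, in addition, $\varphi_1(R')$ and $R''$ lie in $\widetilde Q$. Apply Lemma~\ref{lem:transport} to the constant family $(q,v)$ and the domains $\ul{\varphi_t(R')}$. It shows that $P'$ is isotopic to a $\ul{\widetilde Q}$-straightening $\widetilde P'$. So the middle factor is isotopic to $(\widetilde P')^{-1}P''$, which is supported on $\ul{\widetilde Q}$ by \eqref{eq:difference}.
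\end{proof}

We use the following form of Freedman's classification~\cite{Fre,Boy}. Two compact, oriented, simply-connected topological 4-manifolds whose boundaries are the same oriented integral homology sphere are homeomorphic, provided they have isometric intersection forms and equal Kirby--Siebenmann invariants.

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
By Theorems~\ref{thm:Kreck} and~\ref{thm:PI}, the diffeomorphisms can be isotoped to have support on a $\pi_1$-negligible contractible domain $C$. The manifolds $X\sm\Int C$ and $X\#(-C)$ are smooth and simply-connected. Both have the homology sphere $-\partial C$ as boundary, and both have the intersection form of $X$. So they are homeomorphic.

The connected sum sphere therefore gives a locally flat 3-sphere in $X\sm C$, which cuts off a punctured copy of $-C$ adjacent to $\partial C$. Let $D$ be the union of this piece with $C$. By the van Kampen and Mayer--Vietoris theorems, $D$ is simply-connected and acyclic. Its boundary is $S^3$, so $D$ is homeomorphic to $D^4$ by Freedman's theorem~\cite{Fre}. By construction $C\subseteq\Int D$.
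\end{proof}

\begin{remark}
The same argument places the support of any smooth pseudo-isotopy of a closed $X$ in $D\times I$, where the Alexander trick trivializes it topologically. This recovers the theorem of Perron and Quinn~\cite{Per,Qui,GGHKP} in the case of smooth pseudo-isotopies of closed simply-connected 4-manifolds. The only input from topological 4-manifold theory is Freedman's classification.
\end{remark}

\begin{thebibliography}{GGHKP23}

\bibitem[Boy86]{Boy} S. Boyer, \emph{Simply-connected 4-manifolds with a given boundary}, Trans. Amer. Math. Soc. \textbf{298} (1986), 331--357.

\bibitem[Cas86]{Cas} A. Casson, \emph{Three lectures on new infinite constructions in 4-dimensional manifolds}, in: \`A la recherche de la topologie perdue, Progr. Math. \textbf{62}, Birkh\"auser, 1986.

\bibitem[Cer70]{Cerf} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

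\bibitem[CFHS96]{CFHS} C. Curtis, M. Freedman, W.-C. Hsiang, and R. Stong, \emph{A decomposition theorem for $h$-cobordant smooth simply-connected compact 4-manifolds}, Invent. Math. \textbf{123} (1996), 343--348.

\bibitem[Fre82]{Fre} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ90]{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Gab22]{Gab} D. Gabai, \emph{3-spheres in the 4-sphere and pseudo-isotopies of $S^1\times S^3$}, arXiv:2212.02004.

\bibitem[GGH25]{GGH} D. Gabai, D. Gay, and D. Hartman, \emph{Pseudo-isotopy and diffeomorphisms of the 4-sphere I: loops of spheres}, arXiv:2505.12088.

\bibitem[GGHKP23]{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal, and M. Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

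\bibitem[HW73]{HW} A. Hatcher and J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque \textbf{6} (1973).

\bibitem[Kir96]{Kir} R. Kirby, \emph{Akbulut's corks and $h$-cobordisms of smooth, simply connected 4-manifolds}, Turkish J. Math. \textbf{20} (1996), 85--93.

\bibitem[Kon26]{Kon} H. Konno, \emph{Exotic Dehn twists on sums of 4-manifolds, nuclei, and exotic structures}, arXiv:2611.04541.

\bibitem[KLMM24]{KLMM} H. Konno, J. Lin, A. Mukherjee, and J. Mu\~noz-Ech\'aniz, \emph{On four-dimensional Dehn twists and Milnor fibrations}, preprint, 2024.

\bibitem[KoM24]{KoM} H. Konno and A. Mallick, \emph{On localizing groups of exotic diffeomorphisms of 4-manifolds}, arXiv:2406.11773.

\bibitem[Kre79]{Kre} M. Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, in: Algebraic topology, Aarhus 1978, Lecture Notes in Math. \textbf{763}, Springer, 1979, 643--663.

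\bibitem[KrM20]{KrM} P. Kronheimer and T. Mrowka, \emph{The Dehn twist on a sum of two $K3$ surfaces}, Math. Res. Lett. \textbf{27} (2020), 1767--1783.

\bibitem[KMPW24]{KMPW} V. Krushkal, A. Mukherjee, M. Powell, and T. Warren, \emph{Corks for exotic diffeomorphisms}, arXiv:2407.04696.

\bibitem[Lin23]{Lin} J. Lin, \emph{Isotopy of the Dehn twist on $K3\#K3$ after a single stabilization}, Geom. Topol. \textbf{27} (2023), 1987--2012.

\bibitem[Mat96]{Mat} R. Matveyev, \emph{A decomposition of smooth simply-connected $h$-cobordant 4-manifolds}, J. Differential Geom. \textbf{44} (1996), 571--582.

\bibitem[MS21]{MS} P. Melvin and H. Schwartz, \emph{Higher order corks}, Invent. Math. \textbf{224} (2021), 291--313.

\bibitem[Mil65]{Mil} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem[OP22]{OP} P. Orson and M. Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, arXiv:2207.05986.

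\bibitem[Per86]{Per} B. Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986), 381--397.

\bibitem[Qui86]{Qui} F. Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. \textbf{24} (1986), 343--372.

\bibitem[Sae06]{Sae} O. Saeki, \emph{Stable mapping class groups of 4-manifolds with boundary}, Trans. Amer. Math. Soc. \textbf{358} (2006), 2091--2104.

\bibitem[Shi]{Shi} A. Shivkumar, work on compactly supported diffeomorphisms of exotic $\R^4$'s, as described in \cite[\S1]{KMPW}.

\bibitem[Sto95]{Sto} R. Stong, \emph{A structure theorem and a splitting theorem for simply-connected smooth 4-manifolds}, Math. Res. Lett. \textbf{2} (1995), 497--503.

\end{thebibliography}

\end{document}
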